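# Once-reinforced random walk with small reinforcement is transient and diffusive in every dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that once-reinforced random walk on $\mathbb Z^d$ with small reinforcement is transient and converges to Brownian motion for every $d\ge3$. This is the transient half of the Beffara–Sidoravicius conjecture, previously known for $d\ge6$. The proof applies to a general class of weak, local, lattice-symmetric self-interactions. In particular, the true self-avoiding walk with weak repulsion is transient for $d\ge3$.

## 1. Introduction

### 1.1 Previous results

Once-reinforced random walk (ORRW), introduced by Davis [D], crosses an incident edge with probability proportional to $1+a$ if it has crossed that edge before, and to $1$ otherwise. In the *directed* version, the two orientations of an edge are reinforced separately.

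Van der Hofstad and Holmes [HH] developed an expansion for general self-interacting walks. Their limit theorems need an underlying drift, or at least five coordinates that move as a simple random walk. They write that reaching a model such as ORRW with their method "would require a great advance" [HH, §6.5].

Beffara and Sidoravicius conjectured that for $d\ge3$, ORRW is transient for small $a$ and recurrent for large $a$ (see [K], [EK]). The best previous results are as follows.

- Elboim and Kozma [EK] proved transience and an invariance principle for small $a>0$ when $d\ge6$.
- For $d=3,4,5$, no $a>0$ was known to give either transience or recurrence [BP, §1]. Bou-Rabee and Peres [BP], improving on Collevecchio and Tarrès [CT], proved that the range at time $n$ is at least of order $n^{d/(d+1)}$.
- For the true self-avoiding walk of Amit, Parisi and Peliti [APP] in $d\ge3$, Horváth, Tóth and Vető [HTV] proved diffusive bounds and, for special rates, a central limit theorem. They treat continuous-time versions started from a particular stationary random profile, which excludes the walk with no initial history.

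### 1.2 New results

Let $\mathcal W$ be standard Brownian motion in $\mathbb R^d$. Walks start at $0$ and are linearly interpolated. Convergence of processes is in law, for the topology of uniform convergence on compact sets.

**Theorem 1.** *For every $d\ge3$ there is $a_0>0$ such that, for $|a|\le a_0$, undirected and directed ORRW on $\mathbb Z^d$ satisfy $|X_n|\to\infty$ almost surely and*
$$(X_{nt}/\sqrt n)_{t\ge0}\Rightarrow\sigma\mathcal W\qquad\text{for some constant }\sigma>0 .$$

This is a special case of a general theorem. Write $|\cdot|$ for the sup norm and fix $r_0\ge1$. Given a finite list of nearest-neighbour jumps, the *record* $h(x)$ of a site $x$ is the ordered sublist of jumps starting within distance $r_0$ of $x$, written in coordinates relative to $x$. The family $h=(h(x))_x$ is the *history*.

A *rule* assigns to each record $\omega$ a probability vector $p(\omega,\cdot)$ on the $2d$ unit vectors, equivariantly under signed permutations of the coordinates. The walk starts with the empty history and jumps from $x$ to $x+e$ with probability $p(h(x),e)$. The rule is *$\varepsilon$-weak* if
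$$\Big|p(\omega,e)-\frac1{2d}\Big|\le\varepsilon\cdot\mathrm{length}(\omega),\qquad p(\omega,e)\ge\frac1{4d}\exp(-\varepsilon\,n_e(\omega)),\tag{1.1}$$
where $n_e(\omega)$ is the number of jumps in $\omega$ that start or end at $e$.

**Theorem 2.** *Let $d\ge3$ and $r_0\ge1$.*

*(a) There is $\varepsilon>0$ such that every walk with an $\varepsilon$-weak rule satisfies $|X_n|\to\infty$ almost surely. Moreover, $(X_{\tau_n(t)}/\sqrt n)_{t\ge0}\Rightarrow\mathcal W$ for some random continuous nondecreasing surjections $\tau_n$ of $[0,\infty)$.*

*(b) For each $\theta<\infty$ there is $\varepsilon>0$ with the following property. Suppose that the rule is $\varepsilon$-weak and that*

> **(E)** *given any finite past, the expected number of jumps needed to move more than distance $r$ is at most $r^\theta$, for all $r\ge2$.*

*Then $(X_{nt}/\sqrt n)_{t\ge0}\Rightarrow\sigma\mathcal W$ for some $\sigma>0$.*

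*Proof of Theorem 1 from Theorem 2.* Both rules satisfy (1.1) when $|a|$ is small. To check (E), call a site *saturated* if all its $2d$ edges (outgoing edges, in the directed case) have been crossed. Jumps from saturated sites are uniform. A jump from any other site crosses a new edge with probability at least $c(d)$.

So the expected number of jumps from unsaturated sites, before the walk leaves a ball of radius $r$ about $x$, is at most $Cr^d$. Each of them changes $\|X-x\|_2^2$ by at most $Cr$, and every other jump increases its mean by $1$. The expected exit time is therefore at most $Cr^{d+1}$. ∎

The true self-avoiding walk jumps to a neighbour with probability proportional to $\exp(-gn)$, where $n$ counts previous visits to that neighbour or previous crossings of that edge. It satisfies (1.1) for small $g>0$. Hence it is transient for $d\ge3$, and its path is Brownian up to a time change. We do not prove that this time change is linear. We also do not address large reinforcement or $d=2$.

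### 1.3 Method and credits

We cut the path into steps at a sequence of scales. A step at one scale consists of $\ell^2$ steps at the previous scale. Suppose the law of a step differs by at most $\eta$ from its law with no history. In $d=3$, about $\ell$ of the $\ell^2$ steps meet the past, and each meeting changes the law of the endpoint by about $\eta/\ell$. The error is thus marginal in $d=3$, and it contracts in $d\ge4$. In $d=3$ we gain a power of $\ell$ because the leading term is odd under reflection (Section 7).

Two further ingredients make this rigorous. A coupling confines the influence of the past to a small neighbourhood of the past (Section 3). A potential-theoretic estimate shows that heavily visited regions cannot spread (Section 5).

Comparing the walk with and without its history is the idea behind [HH]. The adversary outside a box, the supermartingale that decouples different boxes, the use of capacity against trapping, and volume exhaustion are ideas from [EK]. Renormalisation using isotropy and several degrees of badness comes from work on random environments [BK, SZ, BZ]. The coupling is in the spirit of disagreement percolation [BM]. We use no theorem from these papers.

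## 2. The induction

### 2.1 Conventions and parameters

We make the walk lazy: at each *tick* it holds with probability $1/2$ and otherwise jumps according to the rule. Holds are not recorded. The *state* $\xi=(h,x)$, consisting of history and position, is a Markov chain. The empty history is $\varnothing$, and $\operatorname{supp}h$ is the set of sites with nonempty record.

From any state the walk leaves every finite set almost surely. Otherwise some site would be visited infinitely often and one of its neighbours finitely often, contradicting the second part of (1.1).

We write $B(x,r)$ for sup-norm balls and $E^{+r}$ for the $r$-neighbourhood of a set $E$. For a signed measure $\nu$, put $\|\nu\|=\sum_z|\nu(z)|$ and $\nu f(x)=\sum_z\nu(z)f(x+z)$. Powers of measures are convolution powers.

Put $A=2d+10$, $j_*=25A$ and $J=4^{j_*}$. We choose, in this order:

1. a small $\beta=\beta(d)>0$;
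2. a much smaller $\kappa=\kappa(d)>0$, and $\delta=\kappa/j_*$;
3. a constant $\Gamma\ge20A$, specified in Section 8;
4. a large integer $\ell_0$;
5. a small $\varepsilon$.

Set
$$\ell_{k+1}=\lceil\ell_k^{1+\delta}\rceil,\qquad N_k=\ell_k^2,\qquad\rho_k=\lceil\log^2\ell_k\rceil .$$
For $1\le j\le j_*$ set
$$\alpha_j=\min\Big\{A,\ \kappa+\frac{(j_*-10-j)_+}{20}\Big\},\qquad M_j=4^{j_*+1-j}\,\Gamma,\qquad j^+=\min(j+10,j_*).$$
Thus $\alpha_j$ is nonincreasing, equals $A$ for $j\le4A$, and equals $\kappa$ for $j\ge j_*-10$. Also $\alpha_{j^+}\ge\max(\kappa,\alpha_j-\frac12)$.

At level $k$ we drop the index $k$ and use primes for level $k+1$. The constants in exponents $O(\kappa)$ and $O(\beta)$ depend only on $d$. Other constants may depend on the parameters chosen before $\ell_0$. All asymptotics are as $\ell\to\infty$, uniformly in $k$. A quantity is *negligible* if it is $O(\ell^{-C})$ for every $C$.

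We use Azuma's inequality and two Chernoff bounds, each valid outside a negligible event. If the conditional probabilities of a sequence of events sum to at most $\lambda$, then at most $\rho(1+\lambda)$ of the events occur. If each conditional probability is at least $p$, then at least $n$ of the first $\lceil n\rho/p\rceil$ events occur.

### 2.2 The reference walk

Let $q_t$ be the law at time $t$ of continuous-time simple random walk, normalised so that each coordinate has variance $t$. For $\ell\le L\le\ell^{2/\delta}$, the *reference walk* $S$ has increments with law $\gamma=q_{L^2}$. We use the following standard consequences of the local limit theorem, Green function estimates and gambler's ruin; see [LL].

**(R1)** For $t\ge1$ and $0\le a\le3$, differences of $q_t$ of order $a$ have supremum at most $Ct^{-(d+a)/2}$ and norm $\|\cdot\|$ at most $Ct^{-a/2}$. For $s\ge1$, the expected number of visits of $S$ to a ball of radius $sL$ is at most $Cs^2$. From distance $s'L$, the walk hits that ball with probability at most $Cs/s'$.

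**(R2)** Fix $C$. Outside a negligible event, the first $\ell^C$ points of $S$ satisfy $|S_i-S_{i'}|\le\frac1{10}L\sqrt{\rho|i-i'|}$, and no ball of radius $sL$, $s\ge1$, contains more than $\rho s^2$ of them. (For the second claim, (R1) and the Markov property give an exponential tail. Take a union bound over centres $S_i$ and dyadic radii.)

**(R3)** Kill the continuous-time walk outside a cube of side $\lambda$. Between points at distances at least $a\lambda$ and $a'\lambda$ from the complement, its kernel at times in $[\lambda^2,2\lambda^2]$ is at least $c(aa')^d\lambda^{-d}$.

**(R4)** If $|z|\le L\log^{2/3}\ell$ and $|z-z'|\le2L$, then $\gamma(z)\le\ell^{o(1)}\gamma(z')$. The mass of $\gamma$ outside this range of $z$ is negligible.

### 2.3 Steps

A *$k$-step* from $\xi$ is the lazy walk from $\xi$, run until a stopping time defined below. Let $\pi_k$ be the law of its displacement when the history is empty. Put
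$$\Delta_k(\xi)=(\text{law of the displacement from }\xi)-\pi_k,\qquad\mathrm{err}_k(\xi)=\|\Delta_k(\xi)\|.$$

A $(-1)$-step is one tick. Put $N_{-1}=\ell_0^{4A}$, $\rho_{-1}=\rho_0$, and
$$L_0^2=\frac{N_{-1}}{2d},\qquad L_{k+1}^2=N_k\sum_zz_1^2\,\pi_k(z)\quad(k\ge0),\qquad\gamma_k=q_{L_k^2},\qquad R_k=10\rho_kL_k .$$

A *plain $(k+1)$-step* from position $Y_0$ consists of successive $k$-steps, ending at $Y_1,Y_2,\dots$. It stops at $i=N_k$, unless it is *truncated* earlier. Truncation occurs at the first $i$ such that $|Y_i-Y_{i'}|>L_{k+1}$ for some $i'\in[i-N_k/\rho_k,i]$.

A $0$-step is a plain $0$-step. For $k\ge0$, call a state *safe* if the displacement law of the plain $(k+1)$-step from it is within $\ell_k^{-1/3}$ of $\gamma_k^{N_k}$ in norm. A *$(k+1)$-step* first *waits*: it runs the walk until the state is safe or the walk has moved distance $L_{k+1}$. It then makes a plain $(k+1)$-step.

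This construction proceeds together with the induction below. Hypothesis (H1) there gives
$$L_{k+1}^2=N_kL_k^2\big(1+O(\ell_k^{1-A})\big),\qquad\ell_k\le L_k\le\ell_k^{2/\delta}.\tag{2.1}$$
Steps have two structural properties.

**(S1)** A $k$-step is a concatenation of at most $2\rho_k$ pieces, each of diameter at most $3L_k$.

**(S2)** The law of a $k$-step from $(h,x)$ depends only on the records in $B(x,R_k)$, and the step changes only those records. The construction commutes with lattice isometries.

Both follow by induction. For (S1) at level $k+1$, take as pieces the waiting period and groups of $\lfloor N_k/\rho_k\rfloor$ consecutive $k$-steps. For (S2), the step and its safety tests use only records within distance $6\rho_{k+1}L_{k+1}+L_{k+1}+1+R_k\le R_{k+1}$. By symmetry, $\pi_k$ has mean zero and scalar covariance.

### 2.4 Tameness, regularity and grades

Write $\xi_0=\xi,\xi_1,\dots$ for the states after successive $k$-steps, and $Y_i$ for their positions. For $n\le N$, call $\xi$ *$n$-tame* (at level $k$) if, with probability at least $1-\ell^{-10}$:

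- $\mathrm{err}_k(\xi_i)\le\ell^{-A}$ for all $i<n$, and
- at most $\ell^\kappa$ of these states fail to be $k$-regular.

A state is *$(k+1)$-regular* if it is $N_k$-tame at level $k$. A state $(h,x)$ is *$0$-regular* if all records in $B(x,R_0)$ have length at most $(2r_0+1)^dn_*$, where $n_*$ is chosen in Section 2.6.

At level $k$, a state has *grade $j$* if $\mathrm{err}_k\le\ell^{-j/4}$ and, when $j=j_*$, it is also $k$-regular. By convention every state has grade $0$.

### 2.5 Experiments and the hypothesis

A *move* is a hold, a recorded nearest-neighbour jump, or a *transfer*, which relocates the walker without changing the history. An *experiment for* $U\subset\mathbb Z^d$ is a random infinite sequence of moves, beginning with a transfer to the starting point with empty history, such that:

1. whenever the walker is in $U$, the next move, given the past, is a tick of the lazy walk;
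2. at most one transfer, counting the initial one, ends in $U$.

Moves from outside $U$ are otherwise arbitrary. The lazy walk itself is an experiment for every $U$. An experiment for $U$ is also one for every subset of $U$.

A *$k$-tile* is a lattice cube $P$ of side $\lceil L_k\rceil$. Its *halo* is $U(P)=P^{+10R_k}$. A *visit* to $P$ begins when the walker is in $P$ and no visit is in progress. It ends when the walker is next outside $P^{+4L_k}$. The *load* of $P$ is the number of visits begun so far. By (S1), at most $2\rho_k$ visits begin during a $k$-step.

Let $\mathcal B_{P,j}$ be the event that, at some time, the walker is in $P$, the load of $P$ is at most $\ell_k^{\alpha_j}$, and the state does not have grade $j$ at level $k$. The *disagreement set* of two histories is the set of sites where their records differ.

**Proposition 3.** *The following hold for every $k\ge0$.*

**(H1)** $\|\pi_k-\gamma_k\|\le\ell_k^{-A}$.

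**(H2)** *The $k$-steps from two $k$-regular states at the same position can be coupled so that, with probability at least $1-\ell_k^{-3}$, they have the same endpoint and the new disagreement set lies within distance $L_k/\sqrt{\ell_k}$ of the old one.*

**(H3)** *For every $k$-tile $P$, every experiment for $U(P)$ and every $1\le j\le j_*$, we have $\mathbb P(\mathcal B_{P,j})\le\ell_k^{-M_j}$.*

### 2.6 The base case

Let $\Omega=P^{+2R_0}$. Let $T$ be the first time some site of $\Omega$ has been left by $n_*$ jumps. Before $T$, all states with position in $P$ are $0$-regular, and each site of $\Omega$ is an endpoint of at most $2n_*+1$ jumps. If $\varepsilon\le1/n_*$, then by (1.1) each possible jump within $\Omega$ has conditional probability at least $c(d)$ before $T$.

From any site of $\Omega$, some path in $\Omega$ of length at most $n_1=\lceil20dR_0\rceil$ reaches the outside of $P^{+4L_0}$ and then enters $P$. Begin a trial of $n_1$ moves whenever the walker is in $\Omega$ and no trial is running. With conditional probability at least $c^{n_1}$, a trial begun before $T$ contains $T$ or begins a new visit. If $T<\infty$, at least $n_*/n_1-2$ trials end before $T$. So for large $n_*$,
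$$\mathbb P(T<\infty\text{ and the load at time }T\text{ is at most }\ell_0^A)\le\ell_0^{-M_1}.$$

Fix such an $n_*$. By (1.1), a $0$-step from a $0$-regular state can be coupled to equal the $0$-step of lazy simple random walk, with probability tending to $1$ uniformly as $\varepsilon\to0$. This gives (H2) and (H3). For lazy simple random walk, truncation has negligible probability, and the local limit theorem gives (H1).

In Sections 3–7 we assume (H1)–(H3) at level $k$ and prove them at level $k+1$. Unless stated otherwise, "step", "tile", "regular" and "grade" refer to level $k$. Put
$$\eta=\ell^{-j_*/4},\qquad m=\lceil\ell^\beta\rceil .$$

## 3. Confining disagreements

Given a sequence of steps, we use independent extra randomness to couple each displacement maximally with a variable of law $\gamma$. These variables are i.i.d., so they are the increments of a reference walk $S$, called the *matched* walk. A *mismatch* at a step from $\xi$ has conditional probability at most $\mathrm{err}(\xi)+\ell^{-A}$. In particular, from an $n$-tame state,
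$$\mathbb P(Y_i=S_i\text{ for all }i\le n)\ge1-2\ell^{-10}.\tag{3.1}$$
By (R2), the plain $(k+1)$-step from an $N$-tame state is truncated with probability $O(\ell^{-10})$, and such a state is safe.

**Lemma 4.** *Let $n\le N$. Sequences of $n$ steps from two $n$-tame states at the same position can be coupled so that, outside an event of probability $O(\ell^{-10})$, their positions agree after each step and their disagreement sets satisfy*
$$\mathcal D_i\subset\mathcal D_0^{+\ell^{2\kappa}L}\qquad(i\le n).$$

*Proof.* While the positions agree, couple the steps from $\xi_i$ and $\bar\xi_i$ by the first applicable rule.

- If $\mathcal D_i$ misses $B(Y_i,R)$, make the steps identical, using (S2).
- If both states are regular, keep the coupling of (H2) on its success event. Couple the two remaining sub-probability laws so that the endpoints agree as often as possible. Their endpoint laws still differ by $\Delta(\xi_i)-\Delta(\bar\xi_i)$.
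- Otherwise, couple the endpoints maximally.

In each case the endpoints differ with probability at most $\mathrm{err}(\xi_i)+\mathrm{err}(\bar\xi_i)$. So, outside probability $O(\ell^{-10})$, all positions agree and, by (3.1), they satisfy (R2).

Call step $i$ *rough* if $\mathcal D_{i+1}\not\subset\mathcal D_i^{+L/\sqrt\ell}$. A step from two regular states is rough with probability at most $\ell^{-3}$. Hence, outside probability $O(\ell^{-10})$, there are at most $2\ell^\kappa+2\rho\le3\ell^\kappa$ rough steps.

A site $z\in\mathcal D_{i+1}\setminus\mathcal D_i$ lies in $B(Y_i,R)$. Link it to a nearest site of $\mathcal D_i$. The link has length at most $2R$, and at most $L/\sqrt\ell$ if step $i$ is not rough. Following links leads from any disagreement to $\mathcal D_0$, using distinct indices $i$.

A stretch of $\lfloor\sqrt\ell\rfloor$ consecutive non-rough links would put that many points $Y_i$ in a ball of radius $2R$, contradicting (R2). So each non-rough stretch has length at most $L$. The whole chain has length at most $(3\ell^\kappa+1)(2R+L)\le\ell^{2\kappa}L$. ∎

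Since $\ell^{2\kappa}L\le L'/\sqrt{\ell'}$, Lemma 4 with $n=N$ proves **(H2) at level $k+1$**.

## 4. Defects

Fix a $(k+1)$-tile $Q$, an experiment for $U(Q)$, and $1\le j\le j_*$. Put
$$K'=(\ell')^{\alpha_j},\qquad\Lambda(b)=Q^{+b}.$$
Partition $\mathbb Z^d$ into a grid of tiles. Let $\mathcal P$ be the set of tiles meeting $\Lambda(9R')$, and let $D$ be their union. Then $|\mathcal P|=\ell^{d+o(1)}$, and the halos of these tiles lie in $U(Q)$.

For $P\in\mathcal P$ and $1\le i\le j_*$, the *risk* $V_{P,i}(t)$ is the supremum of the probability of $\mathcal B_{P,i}$ over all ways of continuing the moves up to time $t$ as an experiment for $U(P)$.

Concatenating nearly optimal continuations shows that the risk is a supermartingale. It cannot increase on a move from outside $U(P)$, since a continuation may prescribe that move. It equals $1$ once $\mathcal B_{P,i}$ has occurred. Initially it is at most $\ell^{-M_i}$, by (H3).

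A *defect set* $Z$ is a possibly empty union of at most $J$ cubes of the following form. Each cube is a block of $(2r+1)^d$ tiles centred at a tile of $\mathcal P$, for a common integer $r\in[\rho,\rho^{4^J}]$, and the centres are at mutual distance at least $r^3L$. There are at most $\ell^C$ defect sets, and $r=\ell^{o(1)}$.

Given $Z$, call a pair $(P,i)$, and its risk, *relevant* if $i<j$ or $P\not\subset Z$.

**Lemma 5.** *With probability at least $1-2\ell^{-2M_j}$, there is a defect set for which all relevant risks remain at most $\ell^{-\Gamma}$ forever.*

*Proof.* Say that $P$ is *$i$-flagged* if $V_{P,i}$ ever exceeds $\ell^{-\Gamma}$, and *flagged* if this happens for some $i$. By the maximal inequality, $P$ is $i$-flagged with probability at most $\ell^{\Gamma-M_i}$, in any experiment for $U(P)$. Since $M_{j-1}=4M_j$, the probability that some tile is $i$-flagged with $i<j$ is at most $\ell^{-2M_j}$.

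Consider $J$ tiles with disjoint halos. For each, form the supremum, over continuations, of the probability of being flagged. Each of these processes is a supermartingale, and at each move all but at most one are nonincreasing. So their product is a supermartingale. Hence all $J$ tiles are flagged with probability at most $(j_*\ell^{-3\Gamma})^J$. Summing over the choice of tiles gives at most $\ell^{-2\Gamma J}=\ell^{-2M_1}$.

Outside these events, the flagged tiles are covered by fewer than $J$ blocks with $r=\rho^2$. Whenever two centres are closer than $r^3L$, delete one and replace $r$ by $2r^3$. This ends in a defect set containing all flagged tiles. ∎

Until the end of Section 7, fix a deterministic defect set $Z$. Put $Z_0=Z$ if $j=1$, and $Z_0=\emptyset$ if $j\ge2$. Let $\zeta$ be the first time that the load of $Q$ exceeds $K'$ or that $\mathcal B_{P,i}$ occurs for a relevant pair.

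## 5. Heavily visited regions do not spread

We mark steps along the trajectory as follows. Put $K=\lfloor\ell^A\rho^{-d-2}\rfloor$. Whenever no marked step is in progress and the walker is in $D\setminus Z_0$, in a tile that is not full, we *launch* a step: we mark the following ticks as a step from the current state. A tile becomes *full* at its $K$th launch. This bookkeeping does not alter the experiment. There are at most $K|\mathcal P|$ launches.

**Lemma 6.** *Outside a negligible event, the following hold at all times before $\zeta$.*

**(G1)** *No tile meeting $\Lambda(5R')$ is full. Those not contained in $Z_0$ have load at most $\frac12\ell^{\alpha_{j^+}}$.*

**(G2)** *Each ball of radius $sL$, $s\ge1$, contains at most $K'\ell^{(d+1)\kappa}s^2$ of the launches made from $\Lambda(5R')$.*

*Proof.* We discard negligible events without comment.

While a tile $P\subset D\setminus Z_0$ is not full, every time spent in $P$ belongs to a launched step. So
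$$\text{load of }P\le2\rho\cdot\#\{\text{launches from }P^{+R}\}\le C\rho^{d+1}K\le\ell^A.\tag{5.1}$$
Therefore, before $\zeta$, launches outside $Z$ are from states of grade $4A$. Launches in $Z$ occur only if $j\ge2$, and are from states of grade $1$. Match the launched steps with a reference walk. The mismatch probabilities in these two cases are at most $2\ell^{-A}$ and $2\ell^{-1/4}$.

*Part 1: sojourns.* Put $w=\ell^{1-\kappa}L$. Consider the radii $b=5R'+10nw$ for integers $1\le n\le\ell^\kappa$, and the disjoint shells $\Lambda(b+4w)\setminus\Lambda(b-4w)$. Call $b$ *clear* if its shell misses $Z$. All but at most $J$ radii are clear.

For clear $b$, let $T_b$ be the minimum of $\zeta$ and the first time a tile meeting $\Lambda(b+2w)$ becomes full. A *sojourn* begins with a launch from $\Lambda(b)$ when no sojourn is in progress. It ends when a launched step ends outside $\Lambda(b+w)$.

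Before $T_b$, the steps of a sojourn follow one another immediately, except for pauses in $Z_0$. Every sojourn starts within $R$ of the boundary of $\Lambda(b)$, apart from at most one *exceptional* sojourn caused by the transfer.

*Part 2: one sojourn.* From any $x\notin Z$, the reference walk avoids $Z$ forever with probability at least $c/r$. Indeed, $x$ lies outside a coordinate half-space containing the nearest cube. By gambler's ruin, with probability at least $c/r$ the walk reaches distance $CrL$ from this half-space before entering it. It then avoids that cube with probability at least $1/2$. It hits any other cube with probability $O(r^{-2})$.

Divide a sojourn into *runs*, ending a run at each mismatch or pause. Along a run the launch points follow a translate of the reference walk. By (R1), a run has a mismatch before $T_b$ with probability at most
$$\ell^{2-A+o(1)}+Cr^2\ell^{-1/4}=o(1/r),$$
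where the first term accounts for launches outside $Z$. So, with conditional probability at least $c/r$, a run is the last of its sojourn to begin before $T_b$. Each sojourn therefore has at most $Cr\rho$ such runs. By (R2), before $T_b$,
$$\text{each sojourn has at most }\ell^{o(1)}s^2\text{ launches in any ball of radius }sL,\ s\ge1.\tag{5.2}$$

*Part 3: counting sojourns.* Start the reference walk at the beginning of a non-exceptional sojourn. By (R3), it hits $Q$ before leaving $\Lambda(b+w)$ with probability at least $\ell^{-d\kappa-o(1)}$. By (R1), it hits $Z$ with probability at most $\ell^{\kappa-1+o(1)}$. So, with conditional probability at least $\ell^{-d\kappa-o(1)}$, the sojourn launches from $Q$ or contains $T_b$.

Different sojourns launching from $Q$ give different visits to $Q$. Hence at most $K'$ sojourns do so before $T_b$, and at most $K'\ell^{d\kappa+o(1)}$ sojourns begin before $T_b$.

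If a tile $P$ meets $\Lambda(b-2w)$, a non-exceptional sojourn launches from $P^{+R}$ before $T_b$ with conditional probability at most $\ell^{\kappa-1+o(1)}$. This is because its first run must hit $P^{+R}\cup Z$ or have a mismatch outside $Z$. With (5.2), this gives
$$\#\{\text{launches from }P^{+R}\text{ before }T_b\}\le\ell^{o(1)}(1+K'\ell^{-3/4})<K-1.\tag{5.3}$$

Let $b_0$ be the smallest clear radius and $T=T_{b_0}$. The count of sojourns, (5.1)–(5.3), and $\alpha_{j^+}\ge\max(\kappa,\alpha_j-\frac12)$ give (G1) and (G2) before $T$. It remains to show that $T=\zeta$.

*Part 4: few tiles are full.* For a union $F$ of tiles of $\mathcal P$, let $G(x)=G_F(x)$ be the expected number of visits to $Q$ by the reference walk from $x$, killed outside $D\setminus(F\cup Z)$. Then $0\le G\le CN$. Also $G-\gamma G=\mathbf 1_Q$ on $D\setminus(F\cup Z)$, and $G=0$ elsewhere.

Let the $i$th launched step go from $x_i$ to $x_i'$. We claim that for all $F$ simultaneously, and all initial segments of the launches before $\zeta$,
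$$\sum_{i:\,x_i\notin Z}\big(G(x_i')-\gamma G(x_i)\big)\ge-KN.\tag{5.4}$$
Each term is $O(N)$ and has conditional mean $O(N\ell^{-A})$. By Azuma's inequality and a union bound, (5.4) fails with probability at most $2^{|\mathcal P|}\exp(-cK/|\mathcal P|)$. This is negligible because $A>2d$.

Suppose $T<\zeta$. Let $F$ be the union of the tiles full at time $T$, and sum over launches before $T$. If $G(x_i')>0$, the next launch is from $x_i'$ and occurs before $T$. Thus $\sum G(x_i')\le\sum G(x_i)$. As $G=0$ on $Z$, (5.4) gives $\sum_{x_i\notin Z}(G-\gamma G)(x_i)\ge-KN$. Hence, by (5.2),
$$\sum_{i:\,x_i\in F\setminus Z}\gamma G(x_i)\le\#\{i:x_i\in Q\}+KN\le K'N\ell^{o(1)}+KN\le KN\ell^{A\delta+o(1)}.$$
Each full tile contains at least $K-1$ of these launches. Using (R4) on $F\setminus Z$ and $G\le CN$ on $Z$, we obtain
$$\sum_{x\in F\cup Z}\gamma G(x)\le L^dN\ell^{A\delta+o(1)}.\tag{5.5}$$

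By reversibility, the left side equals
$$\sum_{y\in Q\setminus(F\cup Z)}\mathbb P_y\big(S\text{ first leaves }D\setminus(F\cup Z)\text{ by entering }F\cup Z\big).$$
This sum has at least $|Q|/2$ terms, since at most one full tile meets $Q$.

Suppose $n$ full tiles meet $\Lambda(7R')$. By (R3), the reference walk from $y\in Q$ makes on average at least $cn(R'/L)^{2-d}$ visits to them before leaving $D$. From any point it makes on average at most $\sum_i\min(1,Cni^{-d/2})\le Cn^{2/d}$ visits to them. So it hits them before leaving $D$ with probability at least $n^{1/3}\ell^{2-d-o(1)}$.

The left side of (5.5) is therefore at least $L^dNn^{1/3}\ell^{-o(1)}$. It follows that $n\le\ell^{3A\delta+o(1)}\le\ell^{\kappa/2}$.

*Part 5: conclusion.* Some clear radius $b\ge b_0$ now has a shell that misses $F$. We have $T_b\le T<\zeta$. The tile that becomes full at $T_b$ meets $\Lambda(b+2w)$ and misses the shell, so it lies in $\Lambda(b-4w)$. This contradicts (5.3). Hence $T=\zeta$. ∎

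## 6. Looking ahead

Call a time $t<\zeta$ *calm* if, up to and including time $t$, (G1) and (G2) hold and all relevant risks are at most $\ell^{-\Gamma/2}$. Let $x_*$ be the endpoint of the transfer into $U(Q)$, if there has been one.

**Lemma 7.** *Let $(h,x)$ be the state at a calm time, with $x\in\Lambda(3R')$. Make successive steps from $\xi_0=(h,x)$, with matched walk $S$. Let $n$ be the minimum of $N$ and the first $i$ with $Y_i\in Z_0$. Outside an event of probability at most $\eta\ell^{-20}$:*

1. *for $i<n$, the state $\xi_i$ has grade $j-1$, and has grade $j^+$ if $Y_i\notin Z$;*
2. *$S$ satisfies (R2), and $|Y_i-S_i|\le2\rho R$ for $i\le n$.*

*The same holds from $\xi_0=(h,y)$, with $m$ in place of $N$, if $y\in\Lambda(3R')$ is at distance more than $(m+12)R$ from $x$ and $x_*$.*

*Proof.* Stop at $n$, or at the first index where assertion 1 fails. Between mismatches, $Y$ follows a translate of $S$. Since $j^+\ge11$, (R1) shows that, at the start or after any mismatch, the probability of a further mismatch before we stop is at most
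$$2N\ell^{-11/4}+Cr^2\ell^{-1/4}\le\tfrac12 .$$
So, outside a negligible event, there are at most $\rho$ mismatches, and assertion 2 holds up to the stopping index.

By (R2), the positions then stay in $\Lambda(4R')$, and the load of each tile grows by at most $\ell^{o(1)}$. By (G1), tiles in this region and outside $Z_0$ keep load at most $\ell^{\alpha_{j^+}}$. Thus a failure of assertion 1 implies $\mathcal B_{P,i}$ for a relevant pair. This has probability at most $j_*|\mathcal P|\ell^{-\Gamma/2}\le\frac12\eta\ell^{-20}$.

For the last statement, continue the experiment by a transfer to $y$ followed by the lazy walk. A tile reachable in $m$ steps has a halo containing neither $x$ nor $x_*$. The continuation is therefore an experiment for each such halo, and the same risk bounds apply. ∎

We record three consequences.

- If $j\ge2$, then $n=N$. By assertion 2, the plain $(k+1)$-step is truncated with probability at most $\eta\ell^{-20}$.
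- If $j>j_*-10$, then $(h,x)$ is $N$-tame and the states $(h,y)$ in the lemma are $m$-tame. Indeed $j-1\ge4A$, $j^+=j_*$, and only $\ell^{o(1)}$ of the $Y_i$ lie in $Z$.
- Time $0$ of the lazy walk is calm for $Z=\emptyset$ and every $j$. So the lemma applies to states with empty history, and these states are $N$-tame.

For any starting state at $x$ and any bounded $f$, telescoping gives
$$\mathbb Ef(Y_N)-\pi^Nf(x)=\sum_{i<N}\mathbb E\big[\Delta(\xi_i)\,\pi^{N-1-i}f(Y_i)\big].\tag{6.1}$$
For the empty history, Lemma 7 with $j=j_*$ therefore yields
$$\|\pi'-\pi^N\|\le2N\eta.\tag{6.2}$$

**Proof of (H1) at level $k+1$.** Let $\bar\gamma=q_{(L')^2/N}$ and $\nu=\pi-\bar\gamma$. The measure $\pi$ is supported in $B(0,R)$. So (H1) gives $(L')^2/N=L^2(1+O(\rho^2\ell^{-A}))$. The heat equation and (R1) then give
$$\|\nu\|\le\ell^{-A+o(1)},\qquad\sum_z|z|^3|\nu(z)|\le L^3\ell^{-A+o(1)}.$$
The measure $\nu$ annihilates polynomials of degree at most two. Taylor's formula and (R1) give $\|\nu\,\bar\gamma^{N-1}\|\le\ell^{-A+o(1)}N^{-3/2}$. Since $\bar\gamma^N=\gamma'$, the binomial expansion yields
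$$\|\pi^N-\gamma'\|\le N\|\nu\,\bar\gamma^{N-1}\|+(N\|\nu\|)^2\le\ell^{-A-1+o(1)}.$$
With (6.2), this gives $\|\pi'-\gamma'\|\le(\ell')^{-A}$. ∎

## 7. The error contracts

**Proposition 8.** *Outside a negligible event, the following holds at every time $t$. If the walker is in $Q$, the load of $Q$ is at most $K'$, and all relevant risks have so far been at most $\ell^{-\Gamma}$, then the state has grade $j$ at level $k+1$.*

A union bound over the $\ell^C$ defect sets, together with Lemma 5, then gives
$$\mathbb P(\mathcal B_{Q,j})\le3\ell^{-2M_j}\le(\ell')^{-M_j}.$$
This is **(H3) at level $k+1$**, and it completes the proof of Proposition 3.

We turn to the proof of Proposition 8. By Lemma 6 we may assume that every time $t$ as in the statement is calm. Let $(h,x)$ be the state at such a time.

### 7.1 The case $j=1$

A state at a calm time, with position in $\Lambda(3R')$ at distance at least $\sqrt\ell L$ from $Z$, is safe. Indeed, the matched walk hits $Z$ with probability at most $\ell^{-1/2+o(1)}$. By Lemma 7, a mismatch occurs before that, within $N$ steps, with probability $O(\ell^{-3/4})$.

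Let $t'\ge t$ be the first time the walker is at distance at least $\sqrt\ell L$ from $Z$. Between $t$ and $t'$ it moves at most $CJ\sqrt\ell L$, and the load of $Q$ does not change.

By Doob's inequality we may assume that the conditional probability of (G1) or (G2) failing before $\zeta$ never exceeds $\ell^{-1}$. Given the past at $t$, some relevant risk ever exceeds $\ell^{-\Gamma/2}$ with probability at most $j_*|\mathcal P|\ell^{-\Gamma/2}\le\ell^{-1}$. So $t'$ is calm with conditional probability at least $1-2\ell^{-1}$.

In that case the waiting period ends at a safe state within distance $CJ\sqrt\ell L$ of $x$. A shift of this size changes $\gamma^N$ by $O(\ell^{-1/2})$ in norm. With (6.2) and (H1), we get $\mathrm{err}_{k+1}(h,x)\le2\ell^{-1/3}\le(\ell')^{-1/4}$.

### 7.2 The cases $2\le j\le j_*-10$

The computation here is valid for all $j\ge2$. Let $|f|\le1$, and put
$$u_i=\gamma^{N-1-i}f,\qquad\tilde\Delta(\xi)=\Delta(\xi)\mathbf 1\{\mathrm{err}(\xi)\le\ell^{-j^+/4}\},\qquad I(\xi)=\sum_{i<N}\mathbb E_\xi\big[\tilde\Delta(\xi_i)u_i(Y_i)\big].$$
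The function $\pi^{N-1-i}f$ differs from $u_i$ by at most $N\ell^{-A}$. Both oscillate by at most $C\rho(N-i)^{-1/2}$ on balls of radius $R$. The measures $\Delta(\xi)$ have total mass zero and support in $B(0,R)$.

Outside the exceptional event of Lemma 7, $\Delta(\xi_i)\ne\tilde\Delta(\xi_i)$ implies both $S_i\in Z^{+2\rho R}$ and $\mathrm{err}(\xi_i)\le\ell^{-(j-1)/4}$. By (R1), these terms contribute to (6.1) at most
$$\ell^{-(j-1)/4+o(1)}\sum_{i<N}(i+1)^{-3/2}(N-i)^{-1/2}\le\ell^{-j/4-3/4+o(1)}.$$
Consequently
$$\mathbb E_{(h,x)}f(Y_N)=\pi^Nf(x)+I(h,x)+O(\ell^{-j/4-1/2}),\qquad|I|\le N\ell^{-j^+/4}.$$
In particular $(h,x)$ is safe, so the $(k+1)$-step ends at $Y_N$ outside probability $\eta\ell^{-20}$. The same holds for $(\varnothing,x)$. Therefore
$$\mathrm{err}_{k+1}(h,x)\le\sup_{|f|\le1}|I(h,x)-I(\varnothing,x)|+O(\ell^{-j/4-1/2}).\tag{7.1}$$
If $j\le j_*-10$, then $N\ell^{-j^+/4}=\ell^{-j/4-1/2}$. Since $j\delta\le\kappa$, the right side of (7.1) is at most $(\ell')^{-j/4}$.

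### 7.3 The cases $j>j_*-10$

Now $\|\tilde\Delta\|\le\eta$ and $K'\le\ell^{2\kappa}$. The state is $N$-tame, hence $(k+1)$-regular. As $j\delta\le\kappa\ll\beta$, by (7.1) it suffices to prove
$$|I(h,x)-I(\varnothing,x)|\le\eta\ell^{-\beta/3}\qquad\text{for all }|f|\le1.\tag{7.2}$$

Put $H=\operatorname{supp}h$ and $W=\ell^{3\kappa}L$. At any calm time, for $y\in\Lambda(3R')$, $i\le N$ and $s\ge1$,
$$\mathbb P_y(S_i\in H^{+sL})\le\ell^{O(\kappa)}s^d(i+1)^{-1/2}.\tag{7.3}$$
This is trivial if $s>\sqrt i$. Otherwise, by (G1), each point of $H\cap\Lambda(4R')$ is within $R$ of a launch point. By (R2), only launch points within $C\rho\sqrt iL$ of $y$ matter. By (G2) there are at most $\ell^{O(\kappa)}i$ of these, and by (R1) each contributes at most $C(\rho s)^di^{-3/2}$.

Write $\mathbb D_y=\mathbb E_{(h,y)}-\mathbb E_{(\varnothing,y)}$. In both expectations, $H$ denotes the support of the given $h$. By (3.1), we may compute probabilities for $Y$ using $S$, at cost $O(\ell^{-10})$.

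**Localisation.** Couple the walks from $(h,x)$ and $(\varnothing,x)$ by Lemma 4. When the coupling succeeds and $Y_i\notin H^{+W}$, their measures $\tilde\Delta(\xi_i)$ are equal, by (S2). Hence
$$I(h,x)-I(\varnothing,x)=\sum_{i<N}\mathbb D_x\big[\mathbf 1\{Y_i\in H^{+W}\}\,\tilde\Delta(\xi_i)u_i(Y_i)\big]+O(\eta\ell^{-8}).$$
By (7.3), term $i$ is at most $\eta\ell^{O(\kappa)}(i+1)^{-1/2}(N-i)^{-1/2}$ in absolute value. Call $i$ a *middle* index if $\min(i,N-i)\ge N\ell^{-\beta}$. The other indices contribute at most $\eta\ell^{O(\kappa)-\beta/2}$.

**Linearisation.** Put
$$v(\xi)=\frac1{\eta R}\sum_zz\,\tilde\Delta(\xi)(z),\qquad\text{so that }|v|\le1 .$$
Let $\nabla$ be the discrete gradient. For middle $i$, Taylor's formula, (R1) and $|Y_i-Y_{i-m}|\le mR$ give
$$\tilde\Delta(\xi_i)u_i(Y_i)=\eta R\,v(\xi_i)\cdot\nabla u_i(Y_{i-m})+O\big(\eta\ell^{O(\beta)}/N\big).$$
By (7.3), the remainders contribute at most $\eta\ell^{O(\beta)-1}$. Note also that $R|\nabla u_i|\le C\rho(N-i)^{-1/2}$.

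**Restarting.** Fix a middle $i$ and consider the walk from $(h,x)$. Given $\xi_{i-m}$, use Lemma 4 to couple its next $m$ steps with $m$ steps from $(h,Y_{i-m})$.

Both starting states are $m$-tame outside probability $\ell^{O(\beta)-3}$. For $\xi_{i-m}$, this follows from Lemma 7 and Markov's inequality. For $(h,Y_{i-m})$, it follows from the last part of Lemma 7, since by (R1) the point $Y_{i-m}$ is within $(m+12)R$ of $x$ or $x_*$ with probability at most $\ell^{O(\beta)-3}$.

The initial disagreement set lies in $\bigcup_{i'\le i-m}B(Y_{i'},R)$. So, when the coupling succeeds, the final values of $v$ agree unless $|Y_i-Y_{i'}|\le W$ for some $i'\le i-m$. By (7.3) and (R1), the probability that this happens and $Y_i\in H^{+W}$ is at most
$$\ell^{O(\kappa)}\sum_{i'\le i-m}(i'+1)^{-1/2}(i-i')^{-3/2}\le\ell^{O(\kappa)}(im)^{-1/2}.$$
The same argument applies to the walk from $(\varnothing,x)$, restarted from $(\varnothing,Y_{i-m})$.

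Define
$$\psi(h,y)=\mathbb D_y\big[\mathbf 1\{Y_m\in H^{+W}\}\,v(\xi_m)\big].$$
Summing the errors over $i$, we have shown
$$I(h,x)-I(\varnothing,x)=\eta R\sum_{i\text{ middle}}\sum_y\gamma^{i-m}(y-x)\,\nabla u_i(y)\cdot\psi(h,y)+O\big(\eta\ell^{O(\kappa)-\beta/2}\big).\tag{7.4}$$

**Cancellation.** The function $\psi$ is defined for every history and satisfies $|\psi|\le2$. It depends only on the records in $B(y,3mR)$, and it vanishes if they are all empty. It changes sign when a point reflection is applied to $(h,y)$.

**Lemma 9.** *Let $\phi:\mathbb Z^d\to\mathbb R^d$ be deterministic and supported in $\Lambda(2R')$, with $|\phi|\le1$ and Lipschitz constant at most $C/L'$. Put*
$$\Psi(h)=L^{-d}\sum_y\phi(y)\cdot\psi(h,y).$$
*Outside a negligible event, the history at every calm time satisfies $|\Psi(h)|\le N\ell^{-1/5}$.*

*Proof.* Initially $\Psi=0$. A step, or part of a step, changes $\Psi$ by at most $C(mR/L)^d=\ell^{O(\beta)}$.

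Put $n=\lceil\sqrt\ell\rceil$. Begin a *block* of $n$ successive steps whenever a launch from $\Lambda(3R')$ occurs at a calm time and no block is in progress. By (G1), at calm times $\Psi$ changes only during blocks, and all blocks but the last consist of launched steps. By (G2) there are at most $N\ell^{O(\kappa)}/n$ blocks.

Consider a block, with initial history $h_0$ and final history $h_n$. Its starting state is tame. Use Lemma 4 to couple it with a block from the same position with empty history, which produces a history $\bar h_n$. When the coupling succeeds,
$$\psi(h_n,y)-\psi(h_0,y)=\psi(\bar h_n,y)$$
unless $y$ is within $4mR$ both of $\operatorname{supp}h_0$ and of some $Y_i$ with $i<n$. Indeed, away from $\operatorname{supp}h_0$ we have $\psi(h_0,y)=0$ and $\psi(h_n,y)=\psi(\bar h_n,y)$. Away from all $Y_i$, both sides vanish. By (7.3),
$$\big|\mathbb E[\Psi(h_n)-\Psi(h_0)-\Psi(\bar h_n)]\big|\le\ell^{O(\beta)}\sum_{i<n}(i+1)^{-1/2}\le\ell^{O(\beta)}\sqrt n .$$

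Reflection in the starting point of the block gives $\mathbb E\sum_y\psi(\bar h_n,y)=0$. Moreover $L^{-d}\sum_y|\psi(\bar h_n,y)|\le n\ell^{O(\beta)}$, and $\phi$ varies by at most $\ell^{-1/2+o(1)}$ over all sites that can contribute. So $|\mathbb E\Psi(\bar h_n)|\le\ell^{O(\beta)}$.

Thus the increment of $\Psi$ over a block is at most $n\ell^{O(\beta)}$, and its conditional mean is at most $\sqrt n\,\ell^{O(\beta)}$, both in absolute value. By Azuma's inequality, outside a negligible event, at all calm times
$$|\Psi|\le\ell^{O(\beta)}\big(N/\sqrt n+\sqrt{Nn}\big)\le N\ell^{-1/5}.\qquad∎$$

Apply Lemma 9 to the functions
$$\phi(y)=\ell^{-(d+1)\beta}(L')^{2d+1}\,\gamma^{i-m}(y-x)\,\nabla\gamma^{N-1-i}(y-z)\,\mathbf 1\{y\in\Lambda(2R')\},$$
for $x\in Q$, $z\in\Lambda(3R')$ and middle $i$. They satisfy its assumptions by (R1), since the discontinuity at the cutoff is negligible. By (2.1) there are at most $\ell^C$ of them, so the conclusion holds for all of them simultaneously.

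Now $\nabla u_i(y)=\sum_zf(z)\nabla\gamma^{N-1-i}(y-z)$. The terms of (7.4) with $y\notin\Lambda(2R')$ or $z\notin\Lambda(3R')$ are negligible. So the main term of (7.4) is at most
$$C\eta R\cdot N\cdot(R')^d\cdot\ell^{(d+1)\beta}(L')^{-2d-1}\cdot L^dN\ell^{-1/5}\le\eta\,\ell^{3-d-1/5+O(\beta)}.$$
Since $d\ge3$, this proves (7.2), and with it Propositions 8 and 3. ∎

## 8. Proof of Theorem 2

From now on we consider only the lazy walk from $(\varnothing,0)$.

### 8.1 Transience

**Lemma 10.** *Let $P$ be a $k$-tile. With probability at least $1-\ell_k^{-\Gamma}$, the load of $P$ never exceeds $\ell_k^\kappa$, and every state of the walk with position in $P$ has grade $j_*$ at level $k$.*

*Proof.* Choose $i$-tiles $P=P_k\subset P_{k+1}\subset\cdots$. At each level $i\ge k$, apply Lemma 6 with $Q=P_{i+1}$, a grid containing $P_i$, $j=j_*$ and $Z=\emptyset$. By (H3), some relevant event $\mathcal B$ occurs with probability at most $\ell_i^{d+1-4\Gamma}$.

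So, outside probability $\ell_k^{-2\Gamma}$, the following implication holds for all $i\ge k$ and at all times:
$$\text{load of }P_{i+1}\le\ell_{i+1}^\kappa\quad\Longrightarrow\quad\text{load of }P_i\le\ell_i^\kappa .$$
At time $t$ every load is at most $t+1$, which is below $\ell_i^\kappa$ for large $i$. Descending to level $k$ proves the first assertion. The second follows from (H3). ∎

Every visit is almost surely finite. Hence any given site is occupied only finitely often with probability at least $1-\ell_k^{-\Gamma}$, for every $k$. So $|X_n|\to\infty$ almost surely.

### 8.2 The path is Brownian

For part (a) put $k_1=0$. For part (b), use (2.1) to choose $k_1=k_1(d,\theta)$ with $L_{k-k_1}^{\theta+1}\le\ell_k^{1/200}$ for all $k\ge k_1$.

Let $\mathcal E_k$ be the event that every state of the walk with position in $B(0,\ell_k^7L_k)$ has grade $j_*$ at each level from $(k-k_1)_+$ to $k+1$. By Lemma 10 and (2.1), we can fix $\Gamma=\Gamma(d,k_1)$ so that $\mathbb P(\mathcal E_k^c)\le\ell_k^{-100}$ for all $k$.

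Let $T_i^k$ be the time at which the $i$th successive $k$-step ends. The first $\ell_k^6$ steps stay in the ball above. Hence their endpoints agree with the matched walk outside probability $O(\ell_k^{-10})$.

For large $n$, (2.1) lets us choose $k$ with
$$\ell_k^{5/2}\le n/L_k^2\le\ell_k^5.\tag{8.1}$$
Set $\tau_n(iL_k^2/n)=T_i^k$ and interpolate linearly. The rescaled matched walk converges to $\mathcal W$ by Donsker's theorem, and $R_k/\sqrt n\to0$. So $X_{\tau_n(\cdot)}/\sqrt n\Rightarrow\mathcal W$. Removing the holds is one more time change. This proves (a).

### 8.3 The clock is linear

Assume (E), and put $\Theta=L_k^2\ell_k^{1/100}$.

*An a priori bound.* Let $i_0=(k-k_1)_+$. Regular states are safe, so on $\mathcal E_k$ there is no waiting at levels $i_0+1,\dots,k$ during the first $\ell_k^6$ steps of level $k$. Each of these steps therefore consists of at most $2L_k^2/L_{i_0}^2$ steps of level $i_0$.

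If $i_0=0$, each $i_0$-step lasts at most $2dL_0^2$ ticks. Otherwise (E), (S1) and the Markov property show that each lasts at most $L_{i_0}^{\theta+1}$ ticks, outside a negligible event. In either case, each of the first $\ell_k^6$ steps of level $k$ lasts at most $\Theta$ ticks.

*A law of large numbers.* Let $\mathsf t(\xi)$ be the expected duration, capped at $\Theta$, of a $k$-step from $\xi$. By (S2) it depends only on the records within $R$ of the position. Define
$$s_k=\frac1{\ell L^2}\sum_{i<\ell}\mathbb E_{(\varnothing,0)}\,\mathsf t(\xi_i)\le\ell^{1/100}.$$

Group the first $\ell^6$ steps into blocks of $\ell$. Stop at the first block whose starting state is not $N$-tame, or before which the step endpoints violate (R2). By Section 8.2, we stop early with probability $O(\ell^{-10})$.

For every earlier block, the proof of (7.3) applies, with (R2) in place of (G2). Use Lemma 4 to couple the block with one having empty history. This shows that the conditional mean of its total capped duration is
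$$\ell s_kL^2+O\big(\Theta\,\ell^{1/2+O(\kappa)}\big).$$
Azuma's inequality and the a priori bound now give, with probability at least $1-\ell_k^{-1}$,
$$\Big|\frac{T_i^k}{iL_k^2}-s_k\Big|\le\ell_k^{-1/3}\qquad\text{for all }\ell_k^2\le i\le\ell_k^6.\tag{8.2}$$

*Comparing scales.* On $\mathcal E_k$, the successive $(k+1)$-steps start from $N_k$-tame states while they are in the ball above. From such a state there is no waiting, and truncation has probability $O(\ell_k^{-10})$. So, with probability at least $1-\ell_k^{-1}$,
$$T^{k+1}_i=T^k_{iN_k}\qquad\text{for }i=\ell_{k+1}^2 .$$
Comparing (8.2) at levels $k$ and $k+1$, and using (2.1), gives $|s_{k+1}-s_k|\le4\ell_k^{-1/3}$.

An untruncated $0$-step lasts $2dL_0^2$ ticks, so $|s_0-2d|\le\ell_0^{-1}$ for small $\varepsilon$. Hence $s_k$ converges to some $s\in[2d-1,2d+1]$.

By (8.1) and (8.2), $\tau_n(t)/n\to st$ in probability, uniformly on compact sets. With Section 8.2, the diffusively rescaled lazy walk therefore converges to $s^{-1/2}\mathcal W$. Asymptotically half of the ticks are jumps, so the original walk converges to $\sigma\mathcal W$ with $\sigma^2=2/s$. This proves (b). ∎

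## References

[APP] D. Amit, G. Parisi and L. Peliti, Asymptotic behavior of the "true" self-avoiding walk, *Phys. Rev. B* 27 (1983), 1635–1645.

[BK] J. Bricmont and A. Kupiainen, Random walks in asymmetric random environments, *Comm. Math. Phys.* 142 (1991), 345–420.

[BM] J. van den Berg and C. Maes, Disagreement percolation in the study of Markov fields, *Ann. Probab.* 22 (1994), 749–763.

[BP] A. Bou-Rabee and Y. Peres, Once-reinforced random walk on $\mathbb Z^d$ has range exponent at least $d/(d+1)$, arXiv:2610.00090.

[BZ] E. Bolthausen and O. Zeitouni, Multiscale analysis of exit distributions for random walks in random environments, *Probab. Theory Related Fields* 138 (2007), 581–645.

[CT] A. Collevecchio and P. Tarrès, Once-reinforced and self-interacting random walks beyond exchangeability, preprint (2025).

[D] B. Davis, Reinforced random walk, *Probab. Theory Related Fields* 84 (1990), 203–229.

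[EK] D. Elboim and G. Kozma, Once-reinforced random walk in high dimensions, arXiv:2601.17972.

[HH] R. van der Hofstad and M. Holmes, An expansion for self-interacting random walks: extended version, arXiv preprint (2007).

[HTV] I. Horváth, B. Tóth and B. Vető, Diffusive limits for "true" (or myopic) self-avoiding random walks and self-repellent Brownian polymers in $d\ge3$, arXiv:1009.0401.

[K] G. Kozma, Reinforced random walk, in *European Congress of Mathematics*, Eur. Math. Soc. (2013), 429–443.

[LL] G. Lawler and V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press (2010).

[SZ] A.-S. Sznitman and O. Zeitouni, An invariance principle for isotropic diffusions in random environment, *Invent. Math.* 164 (2006), 455–567.
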